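\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Os}{O^*}
\newcommand{\PPAD}{\mathrm{PPAD}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1:}}
\newcommand{\ihead}[1]{\medskip\noindent\emph{#1:}}

\title{\bfseries First-Price Auction Equilibria:\\ Polynomial Time for Two Bidders, PPAD-Complete for Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the complexity of computing Bayes--Nash equilibria of first-price auctions for every fixed number of bidders. We work in the standard model, with independent private values, a finite set of bids, and uniform tie-breaking. For asymmetric bidders, equilibria of high precision were known to be efficiently computable when the number of bidders and the number of bids are both constant.

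For two bidders with arbitrary value distributions and an arbitrary bid set, we compute an $\eps$-equilibrium in time polynomial in the input size and $\log(1/\eps)$. If the distributions have finite support, we compute an exact equilibrium in polynomial time. For three bidders, and for every larger fixed number, we prove that finding an $\eps$-equilibrium, with $\eps$ given in binary, is $\PPAD$-complete.

Both results build on the ripple divisions that Barman and Rathi introduced for cake cutting. With two bidders, ripples can be arranged into monotone curves, and equilibrium computation reduces to binary search. With three bidders, a ripple can carry out an arbitrary computation.
\end{abstract}

\tableofcontents

\section{Introduction}

The first-price auction is among the oldest and most widely used ways of selling an item. Each participant submits a sealed bid, and the highest bidder wins and pays her bid. Since bidding one's value is not optimal, predictions about this auction rest on its Bayes--Nash equilibria, whose study goes back to Vickrey~\cite{Vic61}.

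In the standard computational model, each of $n$ bidders draws a private value independently from her own publicly known distribution. Bids come from a finite set, and ties are broken uniformly at random. An equilibrium always exists, and for atomless distributions it can be taken to be pure and monotone~\cite{Ath01}. The proofs use fixed-point theorems and do not supply efficient algorithms.

Filos-Ratsikas, Giannakopoulos, Hollender, Lazos, and Po\c{c}as~\cite{FGH21} proved that equilibrium computation is $\PPAD$-complete when the bidders hold inconsistent, subjective beliefs. They left the complexity of the standard model open. They also gave a high-precision algorithm for instances in which the number of bidders and the number of bids are \emph{both} constant. Chen and Peng~\cite{CP23} obtained an approximation scheme for the standard model, with polynomial running time for each constant $\eps$. These results do not determine the complexity even for two bidders. That case was taken up by Escamocher, Miltersen, and Santill\'an~\cite{EMS09}, whose results mainly concern identical distributions with two possible values.

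We resolve the question for every fixed number of bidders, using an idea from fair division. Barman and Rathi~\cite{BR20} call a partition of an interval a \emph{ripple division} if each agent is indifferent between her piece and the next one. The first cut of such a division determines all the others, so binary search finds one. When the agents' densities have the monotone likelihood ratio property (MLRP), these local indifferences imply that no agent envies any other.

An auction has a similar structure. A monotone strategy cuts the interval of a bidder's quantiles into consecutive pieces, one for each bid. Moreover, MLRP comes for free: for bids $b<b'$, the ratio $(v-b')/(v-b)$ increases with the value $v>b'$. There are, however, two obstacles. Every bidder has her own partition, so a ripple has several free parameters. In addition, a bidder may skip bids, and then one cut does not determine the next.

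\head{Our Results and Techniques} These obstacles can be overcome for two bidders and, unless $\PPAD$ has polynomial-time algorithms, for no larger number.

\ihead{Two Bidders} We compute an $\eps$-equilibrium in time polynomial in the input size and $\log(1/\eps)$ (Theorem~\ref{thm:two}). The distributions may have atoms and gaps, and no relation between them is assumed. For finite supports we obtain an exact equilibrium (Theorem~\ref{thm:exact}).

Our ripples run from the highest bid down to the lowest. They start from two unknowns, which are the (normalized) utilities of the two highest types. We fix the product $t$ of these unknowns and propagate the resulting \emph{curve} of initial conditions. The main observation is that, after every bid, the curve can be trimmed, extended by two segments, and reversed if necessary, so that it stays monotone: along it, one bidder's cut moves up while the other's moves down. The added segments account for skipped bids. Consequently, the two final cuts meet at a unique value $\Phi(t)$. The function $\Phi$ is Lipschitz, and a binary search over $t$ finishes the computation.

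\ihead{Three or More Bidders} For every fixed $n\ge3$, the problem is $\PPAD$-complete (Theorem~\ref{thm:three}). When positive bids are rare, the indifference conditions are linear to first order. With three bidders, their solutions carry two real registers along the sequence of bids, and we can change the basis in which the registers are stored. The second-order effect of ties, applied in suitable bases, produces any desired linear interaction between the registers. This is enough to encode a two-dimensional Brouwer problem. The reduction uses an exponentially small $\eps$, the same regime in which Theorem~\ref{thm:two} runs in polynomial time.

\head{Additional Related Work} Chen and Peng~\cite{CP23} proved $\PPAD$-hardness for independent values, with a growing number of bidders and a specially designed tie-breaking rule. Hardness is also known for discrete subjective priors~\cite{FGHK24} and for correlated priors~\cite{FGHK25,CCC26}. Filos-Ratsikas et al.~\cite{FGHK26} give efficient algorithms for identically distributed values, and they also report a hardness result under independent values and uniform tie-breaking. We know of no earlier polynomial-time algorithm for two general bidders, and of no earlier $\PPAD$-hardness result for a fixed number of independent bidders.

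Shooting downward from the highest bid is a classical numerical method for \emph{continuous} bids~\cite{MMRS94}. Wang, Shen, and Zuo~\cite{WSZ20} use it for discrete values, continuous bids, and a different tie-breaking rule. In those settings the highest bid serves as the single unknown. Our algorithm also has antecedents in the propagation of best-response curves along a path~\cite{EGG06} and in nested binary search for monotone systems of equations~\cite{HLS23}.

Our reduction borrows from Chen and Peng~\cite{CP23} the idea of linearizing an auction by making high values rare. Averaging over nearby samples is due to Daskalakis, Goldberg, and Papadimitriou~\cite{DGP09}. Piecewise-linear simulations of two-dimensional Brouwer problems appear in Mehta~\cite{Meh14} and, with constantly many registers, in Deligkas, Fearnley, and Savani~\cite{DFS20}. Undoing a computation after recording its output goes back to Bennett~\cite{Ben73}.

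\section{Notation and Preliminaries}\label{sec:prelim}

We write $z^+=\max\{z,0\}$. A function increases (or decreases) \emph{at rate $c$} if all its difference quotients are at least $c$ (or at most $-c$).

\head{Problem Instances} An instance consists of rational bids $0=b_0<b_1<\dots<b_m\le1$, with $m\ge1$, and distributions $F_1,\dots,F_n$ on $[0,1]$. The values $v_i\sim F_i$ are independent.

\head{Query Model} Our algorithm accesses $F_i$ through queries that return $\Pr[v_i<z]$ for a rational $z$. We assume that the answers are rational and are produced in polynomial time. This covers explicitly given finite distributions and piecewise-polynomial densities.

\head{Strategies and Utilities} A strategy maps each value to a distribution over bids. Let $G_{i,k}$ be the probability that bidder $i$ bids at most $b_k$, and put $G_{i,-1}=0$. Uniform tie-breaking can be implemented with independent uniform priorities in $[0,1]$. Conditioning on the priority of bidder $i$ shows that her bid $b_k$ wins with probability
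\begin{equation}\label{eq:H}
H_{i,k}=\int_0^1\prod_{j\ne i}\big((1-t)G_{j,k-1}+tG_{j,k}\big)\,dt .
\end{equation}
At value $v$, this bid gives her utility $(v-b_k)H_{i,k}$.

Any sequence $0\le G_{i,0}\le\dots\le G_{i,m}=1$ defines a \emph{monotone strategy}. Generate the value as the $x$-quantile of $F_i$, with $x$ uniform in $(0,1]$, and bid $b_k$ if $G_{i,k-1}<x\le G_{i,k}$. This strategy is pure when $F_i$ has no atoms. A strategy is \emph{non-overbidding} if the bid is almost surely at most the value.

\head{Equilibria} A strategy profile is an \emph{$\eps$-equilibrium} if, for every bidder $i$, her value $v$ and her bid $b_k$ almost surely satisfy
\[
(v-b_k)H_{i,k}\ \ge\ (v-b_j)H_{i,j}-\eps\qquad\text{for all }j.
\]
It is \emph{exact} if $\eps=0$.

Some authors only bound the expected regret by $\eps$. The two notions are polynomially equivalent, by a standard argument (cf.~\cite{CP23}). If the expected regret is at most $\eps$, then each bidder has regret above $\sqrt\eps$ with probability at most $\sqrt\eps$. Replacing those bids by best responses changes each winning probability by at most $n\sqrt\eps$, and gives a $(2n+1)\sqrt\eps$-equilibrium.

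\section{Main Results}

\head{Two Bidders} Section~\ref{sec:two} gives an algorithm for arbitrary distributions and an exact algorithm for finite ones.

\begin{theorem}\label{thm:two}
For two bidders with arbitrary value distributions, a monotone, non-overbidding $\eps$-equilibrium can be computed in time polynomial in the input size and $\log(1/\eps)$. The equilibrium is pure if the distributions are atomless.
\end{theorem}

\begin{theorem}\label{thm:exact}
For two bidders with explicitly given finite value distributions, an exact, rational, non-overbidding equilibrium can be computed in polynomial time.
\end{theorem}

\head{Three or More Bidders} Section~\ref{sec:three} shows that one additional bidder makes the problem hard.

\begin{theorem}\label{thm:three}
Fix $n\ge3$. Given an $n$-bidder instance with finite value distributions and a rational $\eps>0$ in binary, finding an $\eps$-equilibrium is $\PPAD$-complete. Finding a monotone $\eps$-equilibrium is also $\PPAD$-hard when the distributions have piecewise-constant densities.
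\end{theorem}

\section{Monotone Likelihood Ratios in Auctions}\label{sec:mlrp}

This section replaces a bidder's payoffs by positive functions of her quantile that satisfy a quantitative form of MLRP. Intermediate computations may leave $[0,1]$, so we work on the larger interval $J=[-m-2,1]$.

\begin{definition}[Regular Family]
Functions $f_0,\dots,f_m:J\to(0,1]$ form a \emph{$\delta$-regular family} if $f_0\equiv1$ and every ratio $f_k/f_{k-1}$ takes values in $[\delta,1-\delta]$, increases at rate $\delta$, and is $(1/\delta)$-Lipschitz.
\end{definition}

Multiplying consecutive ratios shows that, for $j<k$,
\begin{equation}\label{eq:mlrp}
f_k/f_j\ \text{ takes values in }[\delta^m,1-\delta]\text{ and increases at rate }\delta^m .
\end{equation}

\begin{lemma}\label{lem:regular}
Let $N\ge2(m+4)$ be an integer such that every bid is a multiple of $1/N$, and let $\delta=N^{-3}$. Let $v$ be a bidder's random value and $\hat v=\lfloor Nv\rfloor/N$. There exist a nondecreasing $N$-Lipschitz function $\varphi:J\to[0,1]$ and a $\delta$-regular family $(f_k)$ such that:
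\begin{enumerate}
\item[(i)] $\varphi(x)=0$ for $x\le1/N$, and $\Pr[\hat v\le\varphi(1)]=1$. Every $x\in[0,1]$ is within $2/N$ of the interval
\[ I(x)=\big[\Pr[\hat v<\varphi(x)],\ \Pr[\hat v\le\varphi(x)]\big].\]
\item[(ii)] $|\varphi(x)f_k(x)-(\varphi(x)-b_k)^+|\le1/N$ for all $k$ and $x$.
\item[(iii)] If $k\ge1$ and $f_k(x)/f_{k-1}(x)\ge1/(2N)$, then $\varphi(x)>b_k$.
\end{enumerate}
These functions can be evaluated in time polynomial in the input size, $\log N$, and the length of $x$.
\end{lemma}

The function $\varphi$ is a smoothed quantile function. The proof appears in Appendix~\ref{app:regular}.

\section{Two Bidders}\label{sec:two}

Fix $\delta$-regular families $(f_k)$ for bidder~1 and $(g_k)$ for bidder~2. A \emph{state} is a tuple $\sigma=(x,y,U,V)$ with $x,y\in J$ and $U,V>0$. Informally, the quantiles of bidder~1 above $x$ and those of bidder~2 above $y$ have already been assigned bids. The numbers $U$ and $V$ are the utilities of the two marginal types, divided by their values.

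Suppose that the next bid $b_k$ is assigned to the quantiles in $[x',x]$ and in $[y',y]$. Bidder~1 then wins at $b_k$ with probability $(y+y')/2$. We therefore need $f_k(x)(y+y')/2\le U$, with equality if she uses the bid. This suggests defining
\[
X_k(\sigma)=\frac{2V}{g_k(y)}-x,\qquad Y_k(\sigma)=\frac{2U}{f_k(x)}-y .
\]

\begin{definition}[Ripple]\label{def:ripple}
A state $\sigma'=(x',y',U',V')$ \emph{follows $\sigma=(x,y,U,V)$ at bid $k$} if
\begin{enumerate}
\item[(R1)] $y'\le\min\{y,Y_k(\sigma)\}$, and $y'=Y_k(\sigma)$ whenever $x'<x$;
\item[(R2)] $x'\le\min\{x,X_k(\sigma)\}$, and $x'=X_k(\sigma)$ whenever $y'<y$;
\item[(R3)] $U'=Uf_k(x')/f_k(x)$ and $V'=Vg_k(y')/g_k(y)$.
\end{enumerate}
A \emph{ripple} is a sequence of states $\sigma_k=(x_k,y_k,U_k,V_k)$, for $k=m,\dots,0,-1$, such that $x_m=y_m=1$ and $\sigma_{k-1}$ follows $\sigma_k$ at bid $k$ for all $0\le k\le m$.
\end{definition}

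We seek a ripple whose final cuts $x_{-1}$ and $y_{-1}$ are small and positive. Sections~\ref{sec:exist} and~\ref{sec:compute} show that one exists and can be found efficiently. Sections~\ref{sec:local} and~\ref{sec:proofs} turn it into an equilibrium.

\subsection{Existence of Ripples}\label{sec:exist}

Let $t_0=\delta^{2m}/8$ and fix $t\in[t_0,2]$. We construct curves $\gamma_m,\dots,\gamma_{-1}$ of states. The curve $\gamma_k$ is defined on an interval $[0,L_k]$ and is extended by constants to the rest of $\R$. The first curve is
\[
\gamma_m(s)=(1,1,U,t/U),\qquad U=\delta^{2m}/16+s,
\]
where $L_m$ is chosen so that $U$ ends at $4\delta^{-m}$.

Given $\gamma_k$ with $k\ge0$, let $\alpha_k\in[0,L_k]$ be the parameter at which $x=X_k$, and let $\beta_k\in[0,L_k]$ be the parameter at which $y=Y_k$. Lemma~\ref{lem:curves} will show that both exist and are unique. Put
\[
L_{k-1}=|\alpha_k-\beta_k|+2,\qquad
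\vartheta_k(s)=\operatorname{median}\big\{\beta_k-(s-1)^+,\ \alpha_k,\ \beta_k+(s-1)^+\big\}.
\]
Thus $\vartheta_k$ rests at $\beta_k$ for one unit of time, travels to $\alpha_k$ at unit speed, and rests there for one more unit. For $s\in[0,L_{k-1}]$, write $\sigma=(x,y,U,V)=\gamma_k(\vartheta_k(s))$. Define $\gamma_{k-1}(s)=(x',y',U',V')$ by (R3) and
\begin{equation}\label{eq:step}
x'=\min\{x,X_k(\sigma)\}-(1-s)^+,\qquad
y'=\min\{y,Y_k(\sigma)\}-(s-L_{k-1}+1)^+ .
\end{equation}

The next lemma is the core of the algorithm.

\begin{lemma}\label{lem:curves}
For each $-1\le k\le m$, the curve $\gamma_k$ is well defined and continuous. On $[0,L_k]$ it has the following properties.
\begin{enumerate}
\item[(A1)] The coordinate $x$ is nondecreasing and $y$ is nonincreasing. Both lie in $[k-m-1,1]$. The coordinates $U,V$ lie between $\delta^{O(m^2)}$ and $\delta^{-O(m)}$.
\item[(A2)] For $0\le j\le k$, the function $X_j$ decreases and $Y_j$ increases, at a rate $c_k\ge\delta^{O(m^2)}$.
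\item[(A3)] For $0\le j\le k$, we have $x<X_j$ and $y>Y_j$ at $s=0$. Both inequalities are reversed at $s=L_k$.
\item[(A4)] If $k<m$, then $\gamma_k(s)$ follows $\gamma_{k+1}(\vartheta_{k+1}(s))$ at bid $k+1$. Moreover, $x\le0<y$ at $s=0$, and $y\le0<x$ at $s=L_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use downward induction on $k$. Along $\gamma_m$ we have $x=y=1$, while $U$ increases at rate $1$ and $V$ decreases at rate $\delta^{O(m)}$. At the start $U<\delta^m$ and $V>1$, and at the end $U>1$ and $V<\delta^m$. Since $f_j,g_j\in[\delta^m,1]$, this gives (A1)--(A3).

Now assume the lemma for some $k\ge0$. Along $\gamma_k$, the difference $x-X_k$ increases strictly from a negative value to a positive one. Likewise, $y-Y_k$ decreases strictly from a positive value to a negative one. Hence $\alpha=\alpha_k$ and $\beta=\beta_k$ exist and are unique.

Abbreviate $X=X_k(\sigma)$ and $Y=Y_k(\sigma)$. By definition,
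\begin{equation}\label{eq:positive}
x+X\ge2V>0\qquad\text{and}\qquad y+Y\ge2U>0.
\end{equation}
In particular $X,Y>-1$, so \eqref{eq:step} gives $x',y'\in[k-m-2,1]\subseteq J$. Thus $\gamma_{k-1}$ is well defined and continuous. Rule (R3) multiplies $U$ and $V$ by factors in $[\delta^m,1]$. There are $m+1$ steps in all, so the bounds on $U$ and $V$ follow.

For $0\le j<k$, put $\rho=f_k/f_j$ and $\bar\rho=g_k/g_j$. By (R3), the new state $\sigma'$ satisfies
\begin{equation}\label{eq:next}
X_j(\sigma')=\bar\rho(y')(x+X)-x',\qquad Y_j(\sigma')=\rho(x')(y+Y)-y' .
\end{equation}
We check (R1), (R2), and the monotonicity claims on each part of the new curve.

\smallskip\noindent\emph{First part, $s\le1$: only bidder 1 uses the bid.}
The state $\sigma=\gamma_k(\beta)$ is fixed and $y'=y=Y$. So (R1) and (R2) hold. The coordinate $x'$ increases at unit speed. By \eqref{eq:mlrp}, \eqref{eq:positive}, and \eqref{eq:next}, $X_j(\sigma')$ decreases at rate $1$ and $Y_j(\sigma')$ increases at rate $2\delta^mU$.

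\smallskip\noindent\emph{Last part, $s\ge L_{k-1}-1$: only bidder 2 uses the bid.}
Here $\sigma=\gamma_k(\alpha)$ is fixed, $x'=x=X$, and $y'$ decreases at unit speed. Again (R1) and (R2) hold. The function $Y_j(\sigma')$ increases at rate $1$ and $X_j(\sigma')$ decreases at rate $2\delta^mV$.

\smallskip\noindent\emph{Middle part, if $\beta\le\alpha$: neither bidder uses the bid.}
On $[\beta,\alpha]$ we have $x\le X$ and $y\le Y$. Hence $\sigma'=\sigma$, and (R1) and (R2) hold. The old curve is traversed forward, so all monotonicity properties are inherited.

\smallskip\noindent\emph{Middle part, if $\alpha<\beta$: both bidders use the bid.}
On $[\alpha,\beta]$ we have $X\le x$ and $Y\le y$. Hence $x'=X$ and $y'=Y$, and (R1) and (R2) hold. The old curve is now traversed \emph{backward}. Therefore $x'$ increases and $y'$ decreases, both at rate $c_k$, while $x$ is nonincreasing and $y$ is nondecreasing. Take parameters $s<\tilde s$, and mark the quantities at $\tilde s$ with a tilde. By \eqref{eq:next},
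\[
Y_j(\tilde\sigma')-Y_j(\sigma')
=\big(\rho(\tilde x')-\rho(x')\big)(\tilde y+\tilde y')
+\rho(x')(\tilde y-y)+\big(1-\rho(x')\big)(y'-\tilde y').
\]
The first two terms are nonnegative, by \eqref{eq:mlrp} and \eqref{eq:positive}. The third is at least $\delta c_k(\tilde s-s)$. Exchanging the roles of the bidders in this identity shows that $X_j(\sigma')$ decreases at rate $\delta c_k$.

\smallskip
This proves (A1) and (A2). We may take $c_{k-1}=\min\{1,\delta c_k,2\delta^mw\}$, where $w$ is the lower bound on $U$ and $V$.

Finally, at $s=0$ we have $x'\le0$, and $y'=y=Y>0$ by \eqref{eq:positive}. Equation \eqref{eq:next} then gives
\[
X_j(\sigma')>-x'\ge x'\qquad\text{and}\qquad Y_j(\sigma')=(2\rho(x')-1)y'<y'.
\]
The other endpoint is symmetric. This proves (A3) and (A4).
\end{proof}

By (A4), every point of $\gamma_{-1}$ is the last state of a ripple. The earlier states are recovered by applying $\vartheta_0,\dots,\vartheta_m$ in turn. By (A1) and (A4), the coordinates $x$ and $y$ meet along $\gamma_{-1}$, and their common value is unique. It equals
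\[
\Phi(t)=\max_s\ \min\{x(s),y(s)\},
\]
and it lies between $x(s)$ and $y(s)$ for every $s$.

The rates in (A2) make the whole construction stable. The following proposition is proved in Appendix~\ref{app:stable}.

\begin{proposition}\label{prop:stable}
There is $\Lambda=\delta^{-\poly(m)}$ such that $\alpha_k$, $\beta_k$, and $\gamma_k(s)$ are $\Lambda$-Lipschitz in each of $s$ and $t$. For rational $s,t$, they can be computed to within $\eta$ in time polynomial in $m$, $\log(1/\delta)$, $\log(1/\eta)$, and the lengths of $s,t$, given evaluation access to the two families.
\end{proposition}

\begin{lemma}\label{lem:exist}
The function $\Phi$ is $\Lambda$-Lipschitz, $\Phi(t_0)<0$, and $\Phi(2)=1$. Hence, for every $\mu\in[0,1]$, some ripple has $x_{-1}=y_{-1}=\mu$.
\end{lemma}

\begin{proof}
The Lipschitz bound follows from Proposition~\ref{prop:stable} and the formula for $\Phi$. Consider a ripple with $U_mV_m=t$ and $x_{-1}=y_{-1}=\Phi(t)$.

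Suppose that $\Phi(t)\ge0$. Then $y_{m-1}\ge0$, so (R1) gives $U_m\ge f_m(1)/2\ge\delta^m/2$. The same bound holds for $V_m$. Hence $t\ge\delta^{2m}/4>t_0$.

Suppose that $\Phi(t)<1$. Let $k$ be the largest index with $x_{k-1}<x_k$. Then $x_k=1$, and (R3) and (R1) give $U_m=U_k=f_k(1)(y_k+y_{k-1})/2\le1$. Likewise $V_m\le1$, and hence $t\le1$.

These implications give the two endpoint claims. The last claim follows from the intermediate value theorem.
\end{proof}

\subsection{Computation of Ripples}\label{sec:compute}

\begin{lemma}\label{lem:compute}
For every rational $\mu\in(0,1/2]$, there is a ripple with $x_{-1},y_{-1}\in[\mu,2\mu]$ whose coordinates can be computed to within $\eta$ in time polynomial in $m$, $\log(1/\delta)$, $\log(1/\eta)$, and the length of $\mu$.
\end{lemma}

\begin{proof}
For a given $t$, the function $x(s)-y(s)$ along $\gamma_{-1}$ is nondecreasing and Lipschitz, and it changes sign. By Proposition~\ref{prop:stable}, bisection finds in polynomial time a parameter $s$ with $|x(s)-y(s)|\le\mu/32$. Since $\Phi(t)$ lies between $x(s)$ and $y(s)$, we can estimate $\Phi(t)$ to within $\mu/16$.

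Now bisect $[t_0,2]$, keeping $\Phi<3\mu/2$ at the left endpoint and $\Phi>3\mu/2$ at the right endpoint. Stop if the estimate at the midpoint is within $\mu/8$ of $3\mu/2$. Otherwise the estimate reveals the sign of $\Phi-3\mu/2$, and the invariant can be maintained. Monotonicity of $\Phi$ is not needed.

By the Lipschitz bound, the search stops once the interval is shorter than $\mu/(16\Lambda)$. For the final $t$ and its parameter $s$, both $x(s)$ and $y(s)$ are within $\mu/4$ of $3\mu/2$. Proposition~\ref{prop:stable} lets us compute the ripple ending at $\gamma_{-1}(s)$ to any desired precision.
\end{proof}

\subsection{From Ripples to Best Responses}\label{sec:local}

A ripple tests each bid only against a single marginal type. As in~\cite{BR20}, MLRP extends these local comparisons to all types and all bids.

\begin{lemma}\label{lem:local}
Given a ripple, put $h_j=(y_{j-1}+y_j)/2$. If $x_{k-1}<x_k$, then
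\[
f_k(x)h_k\ge f_j(x)h_j\qquad\text{for all }x\in[x_{k-1},x_k]\text{ and all }0\le j\le m.
\]
The symmetric statement holds for bidder 2.
\end{lemma}

\begin{proof}
Define $W:[x_{-1},1]\to\R$ by setting $W(x)=U_kf_k(x)/f_k(x_k)$ on $[x_{k-1},x_k]$. By (R3), the pieces agree at their common endpoints. By (R1), we have $W=f_kh_k$ on the $k$th piece whenever it has positive length. Also by (R1), $W(x_j)\ge f_j(x_j)h_j$ for every $j$.

Fix $j$. On the $k$th piece, $W/f_j$ is a positive multiple of $f_k/f_j$. By \eqref{eq:mlrp}, it is nonincreasing if $k\le j$ and nondecreasing if $k>j$. So $W/f_j$ attains its minimum at $x_j$, where it is at least $h_j$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:two} and~\ref{thm:exact}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Choose a common multiple $N\ge\max\{12/\eps,2(m+4)\}$ of the denominators of the bids, of polynomial length. Apply Lemma~\ref{lem:regular} to each bidder, and take the ripple of Lemma~\ref{lem:compute} with $\mu=1/(2N)$. We describe and analyze the strategy of bidder~1. Bidder~2 is treated in the same way.

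Call $k$ \emph{active} if $x_{k-1}<x_k$. All $h_j$ lie in $[1/(2N),1]$. For an active $k\ge1$, Lemma~\ref{lem:local} therefore gives $f_k(x_{k-1})/f_{k-1}(x_{k-1})\ge1/(2N)$. By Lemma~\ref{lem:regular}(iii),
\begin{equation}\label{eq:noover}
\varphi(x_{k-1})>b_k\qquad\text{for every active }k\ge1 .
\end{equation}
Some index is active, because $x_{-1}<1$. The smallest active $k$ has $\varphi(x_{k-1})=\varphi(x_{-1})=0$, so it must be $k=0$.

For $1\le k\le m$, compute a nonnegative underestimate $p_k$ of $x_k-x_{k-1}$, with error at most $1/(mN^2)$. Put $\tilde x_k=1-\sum_{j>k}p_j$ for $0\le k\le m$. Then $x_k\le\tilde x_k\le x_k+N^{-2}$. Let $G_{1,k}$ be the point of $I(\tilde x_k)$ nearest to $\tilde x_k$.

This point is the median of three nondecreasing functions of $\tilde x_k$. Hence $G_{1,k}$ is nondecreasing in $k$, and $G_{1,k-1}<G_{1,k}$ only for active $k$. By Lemma~\ref{lem:regular}(i), $G_{1,m}=1$ and $|G_{1,k}-x_k|\le3/N$ for $-1\le k\le m$. We output the monotone strategy defined by $(G_{1,k})_k$. The corresponding bound for bidder~2 and \eqref{eq:H} give $|H_{1,j}-h_j|\le3/N$ for all $j$.

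Suppose that bidder~1 has value $v$ and bids $b_k$. Then $k$ is active. Since $G_{1,j}\in I(\tilde x_j)$ for every $j\ge0$, almost surely
\[
\varphi(x_{k-1})\le\hat v\le\varphi(\tilde x_k)\le\varphi(x_k)+1/N .
\]
By \eqref{eq:noover}, she does not overbid. Moreover, some $x\in[x_{k-1},x_k]$ satisfies $|v-\varphi(x)|\le2/N$ and $\varphi(x)\ge b_k$. For every $j$, Lemmas~\ref{lem:regular}(ii) and~\ref{lem:local} give
\[
(\varphi(x)-b_j)h_j\le\varphi(x)f_j(x)h_j+\tfrac1N\le\varphi(x)f_k(x)h_k+\tfrac1N\le(\varphi(x)-b_k)h_k+\tfrac2N .
\]
Each true utility $(v-b_j)H_{1,j}$ is within $5/N$ of $(\varphi(x)-b_j)h_j$. Her regret is thus at most $12/N\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We use the usual rounding by linear programming. With two bidders, \eqref{eq:H} is linear in the opponent's strategy. Fix a nonempty set of permitted bids for each value of each bidder. Consider the linear program whose variables are $\zeta\ge0$ and strategies supported on the permitted bids. It minimizes $\zeta$ subject to every permitted bid being within $\zeta$ of a best response.

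For every choice of the permitted sets, this program has polynomial encoding length. So there is a polynomial $P$ in the input size such that its optimum is either $0$ or larger than $2^{-P}$. Apply Theorem~\ref{thm:two} with $\eps=2^{-P}$, and permit exactly the bids used by the output. The optimum is then $0$, and an optimal solution is the required equilibrium.
\end{proof}

\section{Three or More Bidders}\label{sec:three}

We reduce from the following problem, which Chen and Deng~\cite{CD09} proved $\PPAD$-complete (see also~\cite{DFS20} for this formulation).

\begin{definition}[Discrete Brouwer]
A Boolean circuit defines a coloring $\chi:\{0,\dots,Q-1\}^2\to\{1,2,3\}$, where $Q$ is a power of two. It satisfies $\chi(0,j)=1$ for all $j$, $\chi(i,0)=2$ for $i>0$, and $\chi=3$ on the rest of the boundary. The task is to find a unit square whose corners include all three colors.
\end{definition}

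In this section, $\Os(z)$ denotes a quantity of absolute value at most $2^{P}z$, where $P$ is a fixed polynomial in the size of the Brouwer instance. The hidden factor never depends on the small parameter being chosen at that point.

\subsection{Two-Register Programs}

A \emph{two-register program} starts from $u^0=p\in\R^2$ and applies gates $s=1,\dots,S$. Gate $s$ has a target $i_s\in\{1,2\}$, rationals $a_s,o_s$, a bounded closed interval $C_s$ with rational endpoints, and a vector $w_s\in\mathbb Q^2$. It computes
\[
c_s=\text{the point of $C_s$ nearest to }a_su^{s-1}_{3-i_s}+o_s,\qquad u^s=u^{s-1}+c_se_{i_s},
\]
where $e_i$ is a standard basis vector. The output is $\Delta(p)=\sum_sc_sw_s$. Let $D=[0,Q-1]^2$.

\begin{lemma}\label{lem:program}
Given a Discrete Brouwer instance, one can construct in polynomial time a two-register program such that every $p\in D$ with
\begin{equation}\label{eq:vi2}
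\Delta(p)\cdot(p'-p)\le1/13\qquad\text{for all }p'\in D
\end{equation}
yields a solution of the instance in polynomial time.
\end{lemma}

The proof, in Appendix~\ref{app:program}, uses the two registers as stacks.

We next treat the gate values as independent variables. Let $\xi=(p,c)$ range over the box $\Xi=D\times\prod_sC_s$. From now on, $u^s=p+\sum_{r\le s}c_re_{i_r}$ is a linear function of $\xi$. For a second vector $\hat\xi=(\hat p,\hat c)$, define $\hat u^s$ in the same way.

\begin{lemma}\label{lem:linear}
One can compute in polynomial time rational $2\times2$ matrices $M_0,\dots,M_S$ and a rational $\nu>0$ with the following property. Put
\[
B(\hat\xi,\xi)=\sum_{s=0}^S\hat u^s\cdot M_su^s-\sum_{s=1}^S\hat c_sc_s .
\]
If $\xi=(p,c)\in\Xi$ satisfies
\begin{equation}\label{eq:vilin}
B(\xi'-\xi,\xi)+\sum_so_s(c'_s-c_s)\le\nu\qquad\text{for all }\xi'=(p',c')\in\Xi,
\end{equation}
then $p$ satisfies \eqref{eq:vi2}.
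\end{lemma}

\begin{proof}
For a small $\tau>0$, let $\nu=\tau^2$ and
\[
B(\hat\xi,\xi)=\sum_s\hat c_s\big(a_su^{s-1}_{3-i_s}-c_s\big)
+\tau\sum_s\Big((w_s\cdot\hat u^s)u^s_{i_s}-(w_s\cdot\hat u^{s-1})u^{s-1}_{i_s}\Big).
\]
This has the required shape, because $\hat c_su^{s-1}_{3-i_s}=\hat u^s_{i_s}u^s_{3-i_s}-\hat u^{s-1}_{i_s}u^{s-1}_{3-i_s}$.

Let $\bar c_s$ be the point of $C_s$ nearest to $a_su^{s-1}_{3-i_s}+o_s$. Changing only $c_s$ to $\bar c_s$ in \eqref{eq:vilin} gives
\[
(\bar c_s-c_s)^2\le\big(a_su^{s-1}_{3-i_s}+o_s-c_s\big)(\bar c_s-c_s)\le\Os(\tau).
\]
By induction on $s$, each $c_s$ is therefore within $\Os(\sqrt\tau)$ of the true gate value on input $p$. Changing only $p$ in \eqref{eq:vilin} gives $\tau\sum_sc_sw_s\cdot(p'-p)\le\tau^2$. Hence $\Delta(p)\cdot(p'-p)\le\Os(\sqrt\tau)$, and a suitable $\tau$ of polynomial length yields \eqref{eq:vi2}.
\end{proof}

\subsection{Ripples for Three Bidders}

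For $z\in\R^3$, write $\Sigma_i(z)=\sum_{j\ne i}z_j$. In our auction, a vector $z_k\in\R^3$ will describe small displacements of the three cuts between $b_k$ and $b_{k+1}$. To first order, the marginal type of bidder $i$ will be indifferent between these bids when $\Sigma_i(z_{k-1})=\Sigma_i(z_{k+1})$. Imposing this condition for both bidders $i\ne d$ says exactly that $z_{k+1}-z_{k-1}$ is a multiple of $\mathbf 1-2e_d$.

Accordingly, the \emph{move $(d,j;c)$} takes $z$ to the unique point of the line $z+\R(\mathbf 1-2e_d)$ whose $j$th coordinate is $c$. A \emph{schedule} is a sequence of moves $(d_t,j_t;\cdot)$, for $t=1,\dots,T$. Each variable $c_s/2$ is the prescribed value of exactly one move, and all other prescribed values are $0$. Starting from $R_0(\xi)=(p_1,p_2,0)$, a schedule produces vectors $R_1(\xi),\dots,R_T(\xi)$ that are linear in $\xi$.

The second-order effect of ties will be given by the bilinear forms
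\[
\Gamma_\omega(\hat z,z)=\sum_{i\ne j}(3\omega_j+\omega_l)\,\hat z_iz_j,\qquad\omega\in\R^3_{\ge0},
\]
where $l$ denotes the bidder other than $i$ and $j$.

\begin{lemma}\label{lem:schedule}
One can compute in polynomial time a schedule and nonnegative rational vectors $\omega^0,\dots,\omega^T$ such that
\[
\sum_{t=0}^T\Gamma_{\omega^t}\big(R_t(\hat\xi),R_t(\xi)\big)=B(\hat\xi,\xi)\qquad\text{for all }\hat\xi,\xi.
\]
\end{lemma}

\begin{proof}
We first realize an arbitrary form $\hat u\cdot Mu$ by a tour that starts and ends at $(u_1,u_2,0)$. Direct calculation gives
\begin{gather*}
(u_1,u_2,0)\xrightarrow{(1,1;0)}(0,u_1+u_2,u_1)\xrightarrow{(3,3;0)}(u_1,2u_1+u_2,0),\\
(u_1,u_2,0)\xrightarrow{(1,1;0)}(0,u_1+u_2,u_1)\xrightarrow{(2,3;0)}(-u_1,2u_1+u_2,0).
\end{gather*}
The first sequence adds twice the first coordinate to the second. The second sequence followed by the first negates the first coordinate. We may also exchange the roles of bidders 1 and 2. Each of these moves is undone by a move with the same $d$ and prescribed value $0$. Hence a closed tour of constant length visits the six vectors
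\[
(\pm u_1,u_2,0),\qquad(\pm u_1,2u_1+u_2,0),\qquad(\pm(u_1+2u_2),u_2,0).
\]
On vectors with third coordinate zero, the weights $(1/3,0,0)$ and $(0,1/3,0)$ give the forms $\hat z_2z_1$ and $\hat z_1z_2$, respectively. The six vectors therefore supply, with either sign, the forms
\[
\hat u_1u_2,\qquad\hat u_2u_1,\qquad(2\hat u_1+\hat u_2)u_1,\qquad\hat u_2(u_1+2u_2).
\]
These are a basis of the bilinear forms on $\R^2$. Since $\Gamma_\omega$ is linear in $\omega$, nonnegative weights on the tour realize any $\hat u\cdot Mu$.

Next consider a gate with $i_s=2$; the other case is symmetric. With $u=u^{s-1}$, use the moves
\[
(u_1,u_2,0)\xrightarrow{(1,3;c_s/2)}\big(u_1-\tfrac{c_s}2,\ u_2+\tfrac{c_s}2,\ \tfrac{c_s}2\big)\xrightarrow{(3,3;0)}(u_1,u_2+c_s,0).
\]
Give the middle vector $z$ the weight $\omega=(1/2,1/2,1/2)$. Then $\Gamma_\omega$ is symmetric, and $\Gamma_\omega(z,z)=4u_1(u_2+c_s)-c_s^2$. By polarization, this vector contributes
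\[
2\big(\hat u^s_1u^s_2+\hat u^s_2u^s_1\big)-\hat c_sc_s .
\]
The schedule begins with a tour for $M_0$. For each $s$, it then performs the two moves of gate $s$, followed by a tour for $M_s-\left(\begin{smallmatrix}0&2\\2&0\end{smallmatrix}\right)$. All remaining weights are zero.
\end{proof}

We now lay the schedule out along the bids. Let $m=2T+2$, and consider arrays $z=(z_{i,k})$ with $1\le i\le3$ and \emph{levels} $1\le k\le m-1$. By convention $z_0=z_m=0$. Let $R(\xi)$ be the array with $R_t(\xi)$ at level $2t+1$ and zeros at all even levels. Choose $A=\Os(1)$ with $\|R(\xi)\|_\infty\le A-1$ on $\Xi$. Define a box $Z=\prod_{i,k}[\underline z_{i,k},\overline z_{i,k}]$ as follows.
\begin{itemize}
\item Level $1$ ranges over $D\times\{0\}$.
\item At level $2t$, coordinate $d_t$ is fixed at $0$.
\item At level $2t+1$, for $t\ge1$, coordinate $j_t$ ranges over $C_s/2$ if move $t$ prescribes $c_s/2$. Otherwise it is fixed at $0$.
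\item All other coordinates range over $[-A,A]$. We call them \emph{free}.
\end{itemize}
Every $z\in Z$ determines a unique $\xi\in\Xi$ such that $z$ and $R(\xi)$ agree outside the free coordinates.

Put $\omega_{i,2t+1}=\omega_i^t$, and $\omega_{i,k}=0$ for even $k$. Write $\lambda_{ij,k}=3\omega_{j,k}+\omega_{l,k}$, where $l$ is again the third bidder. Define linear operators $K$ and $E$ by
\begin{align*}
(Kz)_{i,k}&=\Sigma_i(z_{k-1})-\Sigma_i(z_{k+1}),\\
(Ez)_{i,k}&=\sum_{j\ne i}\Big(\lambda_{ij,k}(z_{j,k}-z_{j,k-1})+\lambda_{ij,k+1}(z_{j,k}-z_{j,k+1})\Big).
\end{align*}
Let $q$ be the array that equals $2o_s$ at the coordinate prescribed to be $c_s/2$, for each $s$, and is zero elsewhere. Lemma~\ref{lem:schedule} gives
\begin{equation}\label{eq:restrict}
R(\hat\xi)\cdot\big(ER(\xi)+q\big)=B(\hat\xi,\xi)+\sum_so_s\hat c_s .
\end{equation}

\begin{lemma}\label{lem:perturb}
Let $\kappa>0$ be sufficiently small, of polynomial length. Suppose that $z\in Z$ satisfies
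\begin{equation}\label{eq:viz}
\big(Kz+\kappa(Ez+q)\big)\cdot(z'-z)\le\Os(\kappa^2)\qquad\text{for all }z'\in Z.
\end{equation}
Then the vector $\xi$ determined by $z$ satisfies \eqref{eq:vilin}.
\end{lemma}

\begin{proof}
We use three facts about $K$. First, it is skew-symmetric. Second, by the definition of a move, $KR(\hat\xi)$ vanishes outside the coordinates $(d_t,2t)$, for every $\hat\xi$.

Third, the submatrix of $K$ on the free coordinates is invertible. To see this, group these coordinates into even and odd levels. The submatrix then has the form $\left(\begin{smallmatrix}0&P\\-P^\top&0\end{smallmatrix}\right)$, with $P$ square. A vector in the kernel of $P$ is a run of the schedule from $0$ with all prescribed values $0$, so it vanishes. Since the submatrix has entries in $\{0,\pm1\}$, Cramer's rule shows that its inverse has norm $\Os(1)$.

Let $r=z-R(\xi)$, which is supported on the free coordinates. The first two facts give $Kz\cdot r=Kr\cdot r+KR(\xi)\cdot r=0$. Form $z'\in Z$ from $R(\xi)$ by adding the sign of $(Kz)_{i,k}$ at each free coordinate. Then \eqref{eq:viz} yields
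\[
\sum_{(i,k)\text{ free}}|(Kr)_{i,k}|=\sum_{(i,k)\text{ free}}|(Kz)_{i,k}|=Kz\cdot(z'-z)\le\Os(\kappa).
\]
By the third fact, $\|r\|_\infty=\Os(\kappa)\le1$.

Now take any $\xi'\in\Xi$, and put $\hat\xi=\xi'-\xi$. The array $z'=z+R(\hat\xi)=R(\xi')+r$ lies in $Z$. Since $z$ vanishes at the coordinates $(d_t,2t)$, we have $Kz\cdot R(\hat\xi)=-z\cdot KR(\hat\xi)=0$. Dividing \eqref{eq:viz} by $\kappa$ and using the bound on $r$ gives
\[
R(\hat\xi)\cdot\big(ER(\xi)+q\big)\le\Os(\kappa)\le\nu .
\]
By \eqref{eq:restrict}, this is \eqref{eq:vilin}.
\end{proof}

\subsection{From Ripples to Auctions}

Let $\kappa$ be a sufficiently small rational of polynomial length, and let $\eta=\kappa^3$. The bids and the precision are
\[
b_0=0,\qquad b_k=\kappa^{3(m+1-k)}\quad(1\le k\le m),\qquad\eps=\kappa^5b_1 .
\]
As notation, we also put $b_{m+1}=1$. Define reference bid distributions by
\[
G^0_{i,m}=1,\qquad G^0_{i,k}=(1+\pi_{i,k})G^0_{i,k-1},\qquad\pi_{i,k}=6\kappa\,\omega_{i,k}+\kappa^2\qquad(1\le k\le m).
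\]
For small $\kappa$ we have $G^0_{i,0}\ge1/2$. Let $H^0_{i,k}$ be the corresponding winning probabilities. For any bid distributions, and $\{i,j,l\}=\{1,2,3\}$, equation \eqref{eq:H} implies
\begin{equation}\label{eq:gap}
H_{i,k+1}-H_{i,k}\ge\tfrac12(G_{j,k}-G_{j,k-1})\,G_{l,k}.
\end{equation}

Each bidder has \emph{anchor values} $\bar v_k=b_{k+1}/2$, for $0\le k\le m$. Bidder $i$ also has \emph{marginal values} $\theta_{i,k}$, for $1\le k\le m-1$, defined by
\begin{equation}\label{eq:theta}
\theta_{i,k}-b_k=\rho_{i,k}(\theta_{i,k}-b_{k+1}),\qquad
\rho_{i,k}=\Big(1+\frac{\eta\kappa q_{i,k}}2\Big)\frac{H^0_{i,k+1}}{H^0_{i,k}} .
\end{equation}
Here $H^0_{i,k}\ge1/4$, and \eqref{eq:gap} gives $H^0_{i,k+1}-H^0_{i,k}\ge\kappa^2/8$. Hence $\kappa^2/10\le\rho_{i,k}-1\le4$. Since $\theta_{i,k}-b_{k+1}=(b_{k+1}-b_k)/(\rho_{i,k}-1)$, we obtain
\begin{equation}\label{eq:order}
b_{k+1}+b_1\le\theta_{i,k}<\bar v_{k+1}.
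\end{equation}
The distribution $F_i$ is supported on these values and is specified by
\[
\Pr[v_i\le\bar v_k]=G^0_{i,k}(1+\eta\,\underline z_{i,k}),\qquad
\Pr[v_i\le\theta_{i,k}]=G^0_{i,k}(1+\eta\,\overline z_{i,k}),
\]
where $\underline z_{i,0}=\underline z_{i,m}=0$. The value $\bar v_0$ has probability at least $1/2$. Every other anchor has probability at least $\kappa^2/2-\Os(\eta)\ge\kappa^2/4$. All these numbers are rational and computable in polynomial time.

\begin{lemma}\label{lem:anchors}
In every $\eps$-equilibrium, a bidder with value $\bar v_k$ bids $b_k$, and bidder $i$ with value $\theta_{i,k}$ bids $b_k$ or $b_{k+1}$.
\end{lemma}

\begin{proof}
Consider the highest bid that any bidder places with positive probability at value $\bar v_0$. For that bidder it wins with probability at least $\frac14\cdot\frac13$. If the bid were positive, her utility would be at most $-b_1/24<-\eps$, whereas bidding $0$ gives nonnegative utility. So every bidder bids $0$ at value $\bar v_0$.

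It follows that every bid wins with probability at least $1/12$. Hence nobody exceeds her value by $b_1/2$ or more. In particular, a bidder whose value is at most $\bar v_k$ bids at most $b_k$.

Assume inductively that all bidders bid $b_{k-1}$ at value $\bar v_{k-1}$. By \eqref{eq:gap}, $H_{i,k}-H_{i,k-1}\ge\kappa^2/16$. At a value $v\ge\bar v_k=\kappa^{-3}b_k/2$, switching from any lower bid to $b_k$ gains at least $v\kappa^2/16-b_k>\eps$. So all such values bid at least $b_k$. This completes the induction for the anchors. The claim for the marginal values follows from \eqref{eq:order}.
\end{proof}

By Lemma~\ref{lem:anchors}, the bid distributions of an $\eps$-equilibrium have the form
\[
G_{i,k}=G^0_{i,k}(1+\eta z_{i,k})\qquad\text{with }z\in Z.
\]

\begin{lemma}\label{lem:expand}
This array $z$ satisfies \eqref{eq:viz}.
\end{lemma}

\begin{proof}
For $k\ge1$, expanding \eqref{eq:H} in $\eta$ gives
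\[
\frac{H_{i,k}}{H^0_{i,k}}=1+\eta\sum_{j\ne i}\big((1-\psi_{ij,k})z_{j,k-1}+\psi_{ij,k}z_{j,k}\big)+\Os(\eta^2).
\]
Writing $l$ for the third bidder, the coefficients are
\[
\psi_{ij,k}=\frac{\int_0^1t(1+\pi_{j,k})(1+t\pi_{l,k})\,dt}{\int_0^1(1+t\pi_{j,k})(1+t\pi_{l,k})\,dt}
=\frac12+\frac{3\pi_{j,k}+\pi_{l,k}}{12}+\Os(\kappa^2)
=\frac{1+\kappa\lambda_{ij,k}}2+\Os(\kappa^2).
\]
By \eqref{eq:theta}, the utility of $b_k$ minus the utility of $b_{k+1}$, at value $\theta_{i,k}$, is therefore
\[
\frac\eta2\,(\theta_{i,k}-b_{k+1})\,H^0_{i,k+1}\Big(\big(Kz+\kappa(Ez+q)\big)_{i,k}+\Os(\kappa^2)\Big).
\]
By \eqref{eq:order}, the factor in front is at least $\eta b_1/8=\eps/(8\kappa^2)$.

If $z_{i,k}<\overline z_{i,k}$, then the value $\theta_{i,k}$ bids $b_{k+1}$ with positive probability. The displayed difference is then at most $\eps$, so $(Kz+\kappa(Ez+q))_{i,k}\le\Os(\kappa^2)$. If $z_{i,k}>\underline z_{i,k}$, this value bids $b_k$ with positive probability, and the same entry is at least $-\Os(\kappa^2)$. Multiplying by $z'_{i,k}-z_{i,k}$ and summing gives \eqref{eq:viz}.
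\end{proof}

\subsection{Proof of Theorem~\ref{thm:three}}

\begin{proof}
For finite distributions, computing a mixed profile with expected regret at most $\eps$ at each value is in $\PPAD$, even for exponentially small $\eps$~\cite{FGHK24}. The conversion in Section~\ref{sec:prelim} gives membership for our notion.

For hardness with $n=3$, construct the auction above from a Discrete Brouwer instance. From any $\eps$-equilibrium we read off $z$, and then $\xi=(p,c)$. Lemmas~\ref{lem:expand}, \ref{lem:perturb}, and~\ref{lem:linear} show in turn that \eqref{eq:viz}, \eqref{eq:vilin}, and \eqref{eq:vi2} hold. Lemma~\ref{lem:program} then produces a trichromatic square.

For fixed $n>3$, add $n-3$ bidders whose value is always $\bar v_0$. The first paragraph of the proof of Lemma~\ref{lem:anchors} applies with winning probability $1/(4n)$ in place of $1/12$, so the new bidders bid $0$. They do not affect the winning probability of any positive bid, and \eqref{eq:gap} remains valid. The rest of the argument is unchanged.

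Finally, replace each atom at $v$ by the same mass spread uniformly over $[v,v+\eps/4]$. The new distributions have piecewise-constant densities, and every quantile moves by at most $\eps/4$. The numbers $G_{i,k}$ of a monotone $(\eps/2)$-equilibrium of the new instance therefore define an $\eps$-equilibrium of the original one.
\end{proof}

\section{Conclusion and Future Work}

With independent values and uniform tie-breaking, high-precision equilibrium computation changes from polynomial time to $\PPAD$-complete between two and three bidders. Both sides of this boundary come from following indifference conditions from one bid to the next.

Our hard instances use exponentially small errors and a growing number of geometrically spaced bids. They do not address inverse-polynomial precision or evenly spaced bids. It would also be interesting to know whether an ordering of the distributions themselves, for example by likelihood ratios, restores tractability for three bidders.

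\appendix

\section{Missing Proofs from Sections~\ref{sec:mlrp} and~\ref{sec:two}}

\subsection{Proof of Lemma~\ref{lem:regular}}\label{app:regular}

\begin{proof}
For $1\le j\le N$, let $q_j$ be the least multiple of $1/N$ with $\Pr[\hat v\le q_j]\ge j/N$. Binary search finds it with $O(\log N)$ queries. Set $\varphi=0$ on $[-m-2,1/N]$ and $\varphi(j/N)=q_j$ for $2\le j\le N$, and interpolate linearly. This function is nondecreasing and $N$-Lipschitz. One evaluation needs at most two of the $q_j$.

Let $x\in[j/N,(j+1)/N]$, with $0\le j<N$. Since $\varphi(x)\le q_{j+1}$, we have $\Pr[\hat v<\varphi(x)]\le x+1/N$. If $j\ge2$, then $\varphi(x)\ge q_j$, so $\Pr[\hat v\le\varphi(x)]\ge x-1/N$. If $j<2$, then $x\le2/N$. This proves (i).

For $k\ge1$, let
\[
r^0_k(x)=\begin{cases}\dfrac{\varphi(x)-b_k}{\varphi(x)-b_{k-1}}&\text{if }\varphi(x)>b_k,\\[2mm] 0&\text{otherwise.}\end{cases}
\]
Since $b_k-b_{k-1}\ge1/N$, this function is nondecreasing, $N^2$-Lipschitz, and at most $1-1/N$. The product telescopes to give $\varphi\prod_{j=1}^kr_j^0=(\varphi-b_k)^+$.

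Now put $r_k(x)=r^0_k(x)+\delta(x+m+3)$ and $f_k=\prod_{j=1}^kr_j$. On $J$, the added term has slope $\delta$ and lies between $\delta$ and $(m+4)\delta\le1/(2N^2)$. Hence the family is $\delta$-regular and (iii) holds. All factors lie in $[0,1]$, so the perturbation changes each product by at most $m/(2N^2)\le1/N$. This proves (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:stable}}\label{app:stable}

\begin{proof}
Call a constant \emph{moderate} if it is at most $\delta^{-\poly(m)}$. By (A1), all curves lie in a box $\Omega=J^2\times[1/C,C]^2$, with $C$ moderate. On $\Omega$, the functions $X_k$ and $Y_k$ have moderate Lipschitz constants.

When applying \eqref{eq:step} and (R3) to approximate data, we first restrict $s$ to the current parameter interval. We then project $x',y'$ onto $J$, and $U',V'$ onto $[1/C,C]$. This does not alter the exact curves. The resulting map from $(\sigma,s,L_{k-1})$ to the new state has a moderate Lipschitz constant. Also, $\vartheta_k$ is $1$-Lipschitz in each of $s,\alpha_k,\beta_k$. Composing at most $m+1$ steps shows that all curves $\gamma_k$ have a common moderate Lipschitz constant in $s$.

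Suppose that a map $\tilde\gamma:\R\to\Omega$ is uniformly within $e$ of $\gamma_k$, and that $|\tilde L-L_k|\le e$. Along $\gamma_k$, the function $x-X_k$ increases at rate $c_k$ on $[0,L_k]$ and vanishes at $\alpha_k$. Since $1/c_k$ is moderate, there is a moderate $C'$ with the following property. At every $s\in[0,\tilde L]$ with $|s-\alpha_k|>C'e$, the value of $x-X_k$ at $\tilde\gamma(s)$ has the sign of $s-\alpha_k$.

Therefore every zero of this approximate function in $[0,\tilde L]$ is within $C'e$ of $\alpha_k$. Bisection on its sign, run until the interval has length $e$, returns a point within $(C'+1)e$ of $\alpha_k$. The same statements hold for $\beta_k$. Using such points in \eqref{eq:step} approximates $\gamma_{k-1}$ and $L_{k-1}$ to within $C''e$, where $C''$ is moderate and independent of $k$. Over all steps, the error grows by a factor of at most $(C'')^{m+1}$, which is still moderate.

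Taking the approximations to be the exact curves for another parameter $t'$ proves the Lipschitz bound in $t$. For the algorithm, compute and store approximations of $\alpha_m,\beta_m,\dots,\alpha_0,\beta_0$ in this order, by bisection. An evaluation of the approximate $\gamma_{k-1}$ makes only one call to the approximate $\gamma_k$, so it takes at most $m+1$ steps. Round all intermediate results to $\poly(m,\log(1/\delta))+\log(1/\eta)$ binary places. The error estimate above then gives precision $\eta$ in polynomial time.
\end{proof}

\section{Proof of Lemma~\ref{lem:program}}\label{app:program}

\begin{proof}
Unless stated otherwise, gates have $w_s=0$. We use two elementary facts. First, a gate is undone by the gate with the same target and data $-a_s,-o_s,-C_s$. Second, a continuous piecewise-linear function that is constant on both unbounded pieces is a constant plus a sum of ramps. Such a function of one register can thus be added to the other register, using one gate per summand.

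\ihead{Stacks} We say that a register \emph{holds the stack} of bits $\beta_1,\dots,\beta_r$, with $\beta_r$ on top, if its value is $e+\sum_jW_j\beta_j$. Here $|e|\le Q$, and the weights are fixed in advance with
\[
W_j\ge4(Q+W_1+\dots+W_{j-1}).
\]
Different settings of the top two bits place the register in disjoint intervals. So any Boolean function of these bits agrees with a piecewise-linear function of the register that has constantly many pieces. We can push the value of this function onto the other stack, using a new, sufficiently large weight.

After pushing a copy of one of the top two bits, we can delete the original by subtracting its weight times the copy. Thus either of the top two bits can be moved to the other stack. By moving bits across and back, we can exchange any two adjacent bits, and so reorder a stack at will. We can also compute the NAND of the top two bits. Hence any Boolean circuit can be evaluated on a stack with polynomially many gates. Each push multiplies $Q+\sum_jW_j$ by a constant, so all weights have polynomial length.

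\ihead{Reading the input} Call a point of $(0,Q)^2$ \emph{good} if both coordinates are at distance at least $1/30$ from the integers. Suppose that the registers contain a good point, and view both as empty stacks. The leading binary digit of the integer part of register~1 is given by a ramp function. Push it onto stack~2, and subtract its contribution from register~1. Repeat for the other digits. Then move all these digits to stack~1, which restores register~2 exactly. Extract the digits of register~2 in the same way. Stack~1 now holds the integer parts of both coordinates.

\ihead{The program} Put $d_1=(1,0)$, $d_2=(0,1)$, and $d_3=(-1,-1)$. For each $j=1,\dots,12$, perform the following steps.
\begin{enumerate}
\item Add $j/13$ to both registers, read their integer parts, and compute the indicator bits of the three colors.
\item For each color $i$, bring its indicator to the top of a stack. Copy it to the other register by a single gate with range $[0,1]$ and $w_s=d_i$, and undo this gate.
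\item Undo all the remaining gates of this round, in reverse order.
\end{enumerate}
Each round restores the registers to $p$, whether or not the sample $p+(j/13,j/13)$ is good. A good sample contributes $d_i$ to $\Delta(p)$, where $i$ is the color of its integer part. A bad sample contributes a vector in $[-1,1]^2$.

\ihead{Correctness} The offsets are at least $1/13$ apart modulo $1$, and $1/13>2/30$. So each coordinate makes at most one sample bad, and at least ten samples are good. Let $n_i$ count the good samples of color $i$. Then
\[
|\Delta_i(p)-(n_i-n_3)|\le2\qquad\text{for }i=1,2.
\]

Let $p$ satisfy \eqref{eq:vi2}, and fix $i\in\{1,2\}$. If $n_i-n_3\ge4$, then $\Delta_i(p)\ge2$, and \eqref{eq:vi2} forces $p_i\ge Q-1-1/26$. The $i$th coordinate of every sample then has integer part $Q-1$. Color $i$ does not occur on that side of the grid, a contradiction. If $n_i-n_3\le-4$, then similarly $p_i\le1/26$. The $i$th coordinate of every sample has integer part $0$, where color $3$ does not occur. This is again a contradiction.

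Hence $|n_1-n_3|\le3$ and $|n_2-n_3|\le3$. If one of the three counts were zero, their sum would be at most $9$. So all three colors occur among the good samples. The integer parts of the samples differ by at most one in each coordinate, and they give the required square.
\end{proof}

\end{document}
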